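\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{Lagrangian tori in rational symplectic four-manifolds are unknotted}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract: }

A closed symplectic four-manifold is rational if it is diffeomorphic to $S^2 \times S^2$ or to a
blow-up of the projective plane. We prove that in such a manifold, whatever its symplectic form,
any two Lagrangian tori are Lagrangian isotopic.

\subsection{Results}

A closed symplectic four-manifold $(X,\omega)$ is called rational if $X$ is diffeomorphic to
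$S^2\times S^2$ or to $\C P^2 \# N \overline{\C P}{}^2$, $N \geq 0$. Lagrangian tori are embedded
and unparametrized, and a Lagrangian isotopy is a smooth path of such tori. A deformation is a
smooth path $(\omega_t,L_t)$, $t\in[0,1]$, where $\omega_t$ is a symplectic form and $L_t$ an
$\omega_t$-Lagrangian torus. The class of $\omega_t$ is allowed to vary.

\begin{theorem}
\label{main}
In a rational symplectic four-manifold, any two Lagrangian tori are Lagrangian isotopic.
\end{theorem}

\begin{corollary}
Every Lagrangian torus $L$ of a rational symplectic four-manifold $X$ is Lagrangian isotopic to a
Clifford torus in a Darboux ball. In particular, it bounds a solid torus and
$\pi_1(X\setminus L)\cong\Z$. $\square$
\end{corollary}

Dimitroglou Rizell, Goodman and Ivrii proved that any two Lagrangian tori are Lagrangian isotopic
in $\R^4$, in $\C P^2$ and in the monotone $S^2\times S^2$, see Theorem A of \cite{DGI}. We deduce
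Theorem \ref{main} from their result and from the following one.

\begin{theorem}
\label{defo}
Let $X$ be a closed connected four-manifold with $b_1=0$ and $b_2^+=1$, and let $(\omega_t,L_t)$ be
a deformation with $[\omega_0]=[\omega_1]$. Then there is a diffeomorphism $\phi$ isotopic to the
identity such that $\phi^*\omega_1=\omega_0$ and $\phi^{-1}(L_1)$ is Lagrangian isotopic to $L_0$.
\end{theorem}

Without the tori this is a theorem of McDuff \cite{McD2}, proved by inflation along holomorphic
curves. The difficulty is to keep a Lagrangian torus during the inflation. Welschinger \cite{Wel}
showed, by stretching a flat neck and capping off the limit, that holomorphic curves have zero
intersection index with the torus. We refine his argument to find how the curves can meet the torus
in a one-parameter family. We then inflate along the broken curves, except at some times where a
plane of Maslov index zero appears and the torus has to be moved.

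\medskip

Fix a deformation. After moving it by diffeomorphisms, we assume that $L_t=L$ and that $L$ has a
neighbourhood $W=\{(p,\theta)\in\R^2\times\R^2/\Z^2 : |p|\leq r\}$ on which every $\omega_t$ equals
$dp_1\wedge d\theta_1+dp_2\wedge d\theta_2$. A positive function $f$ of $|p|$ defines there a
compatible almost complex structure, whose $(1,0)$-forms are spanned by
$$\zeta_1=f\,dp_1+\ii\, d\theta_1,\qquad \zeta_2=f\,dp_2+\ii\, d\theta_2 .$$
Given a primitive $v\in\Z^2$, coordinates along $v$ are obtained by applying the same rotation to
$p$ and $\theta$, so that $v$ directs the first axis. Then $\theta_2$ takes values in a circle, and
the flat cylinders $\{(p_2,\theta_2)=\mathrm{const}\}$ are holomorphic for every $f$.

Let $K\geq20$, and let $J_t$ be a path of $\omega_t$-compatible structures on $X\setminus L$ given
on $W\setminus L$ by $f=K/|p|$. They have a negative cylindrical end over the unit cotangent bundle
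of the flat torus. For a large integer $R$, set $q=e^Rp$ and define $J_t^R$ on $X$ by replacing $f$
with $e^Rf_0(|q|)$, where $f_0(s)=1$ for $s\leq10$ and $f_0(s)=K/s$ for $s\geq K$. Letting
$R\to\infty$ is the neck stretching of \cite{EGH}.

By a $J_t$-curve we mean a connected non-constant punctured holomorphic curve of finite energy in
$X\setminus L$, possibly closed. It is simple if it is not a multiple cover. Each of its ends $e$ is
asymptotic to the $d_e$-fold cover of a closed geodesic of primitive class $v_e$. The position of
$e$ is $\vartheta_e=\det(v_e,\theta)\in\R/\Z$, where $\theta$ is any point of this geodesic. Two
ends are called parallel if $v_e=\pm v_{e'}$. We use three standard facts, see
\cite{HWZ,Bou,Sie,Wen} and, for tori, \cite{CM,DGI}.

\medskip

{\it Asymptotics.} In coordinates along $v_e$ in which the geodesic is $\{\theta_2=0\}$, the end $e$
is a $d_e$-valued graph $(p_2,\theta_2)=(P,\Theta)(p_1,\theta_1)$ over $p_1>0$, and
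\begin{equation}
\label{CR}
P_{p_1}=\Theta_{\theta_1},\qquad \Theta_{p_1}=-f^2P_{\theta_1}.
\end{equation}
Let $\ell=d_e|v_e|$ be its length. The linearized equation, where $f=K/p_1$, has the modes
$\Theta=p_1^\lambda\sin(2\pi w\theta_1/\ell+\mathrm{const})$, with
$\lambda(\lambda+1)=(2\pi wK/\ell)^2$. Unless the end is flat, its leading term is a non-zero
multiple of such a mode with $\lambda>0$, hence with $w\geq1$. We call the end ordinary if $w=1$. If
$\ell\leq K$, then $\lambda>2$, so that
\begin{equation}
\label{decay}
P=O(p_1^3),\qquad \Theta=O(p_1^2),
\end{equation}
with the same bounds for the derivatives $p_1\partial_{p_1}$ and $\partial_{\theta_1}$.

\medskip

{\it Index and adjunction.} Let $\chi(Z)$ be the Euler characteristic of the punctured domain of a
curve $Z$, and $c(Z)$ its first Chern number relative to
$\partial_{\theta_1}\wedge\partial_{\theta_2}$. Its index, the positions being free, and its normal
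degree are
$$\ind(Z)=2c(Z)-\chi(Z),\qquad n(Z)=c(Z)-\chi(Z)=\tfrac12\big(\ind(Z)-\chi(Z)\big).$$
The index has the parity of the number of ends. For immersed $Z$, $n(Z)$ is the degree of the normal
bundle relative to the framing $(\partial_{p_2},\partial_{\theta_2})$ of the ends. Define
$Z\cdot Z'$ by pushing $Z'$ with an isotopy which is a small generic translation of $\theta$ on $W$.
Simple curves with distinct images satisfy $Z\cdot Z'\geq0$, and a simple curve satisfies
\begin{equation}
\label{adj}
Z\cdot Z=n(Z)+2\delta(Z)+\mathrm{wr}(Z),\qquad \mathrm{wr}(Z)\geq\sum_e(d_e-1).
\end{equation}
Here the integer $\delta(Z)\geq0$ vanishes exactly when $Z$ is embedded, and $\mathrm{wr}(Z)$ is the
total writhe of the braids formed by the ends. The braid of one ordinary end has writhe $d_e-1$.

\medskip

{\it Genericity.} Fix finitely many points in $X\setminus W$. For a generic path $J_t$, the
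following holds for every $t$. Let $Z_1,\dots,Z_l$ be simple $J_t$-curves with distinct images,
whose union contains $k'$ of the points. Assume that the positions of their ends satisfy $\rho$
independent linear relations with integer coefficients, and that $\sigma$ of these ends are not
ordinary. Then
\begin{equation}
\label{gen}
\sum_i\ind(Z_i)\geq 2k'+\rho+2\sigma-1 .
\end{equation}
For $t=0$, $t=1$ and all but countably many other times, this holds without the term $-1$. We call
these times regular. This is the usual Sard--Smale argument. Every simple curve has injective points
outside $W$, so the universal moduli spaces are regular, also with fixed orbits and with exponential
weights. A non-ordinary end is imposed by a weight slightly beyond the exponent of the two modes
$w=1$, which lowers the index by two.

\medskip

We call a simple plane of index $-1$ a Maslov zero plane. By (\ref{gen}), there is at most one at
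any time and none at regular times.

Until the end of the proof of Theorem \ref{defo}, we assume that $b_1=0$ and $b_2^+=1$. Then $[L]$
is rationally trivial, being isotropic and orthogonal to $[\omega_t]$. We identify homology and
cohomology by duality. Call $A\in H_2(X;\Z)$ admissible if $A^2>0$, if $A\cdot E>0$ for every
exceptional sphere $E$, if $k=\frac12(A^2+c_1(A))$ is positive, and if the Gromov invariant which
counts connected embedded curves of class $A$ through $k$ points is non-zero. This notion is
invariant under deformations of the symplectic form. By the work of Taubes \cite{T} and the
wall-crossing formula, every large enough integral multiple of the class of a rational symplectic
form is admissible, see \S 2 of \cite{McD2}.

Fix an admissible class $A$ and $k$ points of $X\setminus W$. Choose $K\geq\max_t\omega_t(A)/r$, and
then a generic path $J_t$. By Stokes' theorem, the ends of a $J_t$-curve of area at most
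$\omega_t(A)$ have length at most $K$, so they satisfy (\ref{decay}). Let $\mathcal M_R$ be the
space of pairs $(t,C)$, where $C$ is a connected embedded $J_t^R$-holomorphic curve of class $A$
through the $k$ points. Since $W$ contains no closed curve, our genericity suffices to make every
$\mathcal M_R$ a compact one-dimensional cobordism, as in \cite{McD2}. The Gromov invariant is
non-zero, so $\mathcal M_R$ contains an arc from $t=0$ to $t=1$.

A limit at time $t$ is a holomorphic building obtained, by the compactness theorem of \cite{BEHWZ},
from a sequence $(t_j,C_j)\in\mathcal M_{R_j}$ with $t_j\to t$ and $R_j\to\infty$. Its top level
defines a cycle $Z=\sum m_iZ_i$ of distinct simple $J_t$-curves, which contains the $k$ points. The
inner pieces are the components of $C_j\cap\{|p|\leq r'\}$, for $r'$ small and then $j$ large. Their
boundary circles correspond to the ends of the top level.

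\begin{lemma}
\label{cap}
Every limit has the following properties.

1) The classes $d_ev_e$ of the ends of an inner piece add up to zero. In particular, an inner piece
has at least two ends.

2) If $Z$ has ends, their positions satisfy a linear relation with positive integer coefficients.

3) If the ends of an inner piece are parallel, they all lie over the same unoriented geodesic, and
$\theta_2$ is almost constant on the piece.

4) $A^2\geq Z\cdot Z$. If the ends of $Z$ are not all parallel and $Z_i$ has an end, then
$A^2\geq Z\cdot Z+m_i$.
\end{lemma}

{\bf Proof:}

An inner piece has non-empty boundary since $W$ is exact, and this boundary is null-homologous in
$W$. This gives 1).

Let $S$ be the union of the inner pieces. Geodesics have constant direction, so the map
$p:(S,\partial S)\to(\{|p|\leq r'\},\{|p|=r'\})$ has degree zero. This is the observation of
\cite{Wel}. The real part of $\zeta_1\wedge\zeta_2$ vanishes on $S$, hence
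$$\int_S d\theta_1\wedge d\theta_2=\int_S f^2\,dp_1\wedge dp_2=0 .$$
In the limit, the geodesics bound a chain of zero area in $L$. Translating a primitive geodesic to
the origin sweeps the area $\vartheta_e$ modulo $\Z$, up to a common sign. Geodesics through the
origin whose classes add up to zero bound a lattice polygon, whose area lies in $\frac12\Z$. Thus
$2\sum_i m_i\sum_{e\subset Z_i}d_e\vartheta_e=0$, which is 2).

For 3), take coordinates along the common direction and restrict $(p_2,\theta_2)$ to the piece. Over
a value whose second coordinate is not attained on the boundary, this map has degree zero, as we see
by letting $p_2\to\infty$. The flat cylinders are holomorphic, so by positivity of intersections
this value is not attained. Hence $\theta_2$ takes the same values on the piece as on its boundary.
The piece is connected, and 3) follows.

For 4), represent $A$ by $Z$, with its ends made flat near $L$ and capped off by a two-chain of $L$.
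Near $L$, this cycle lies over the rays $\R_+v_e$ of the $p$-plane. Push it off itself by a small
translation of $\theta$ and by a much smaller translation of $p$, with generic vector $p_0$. The two
caps meet nothing. We get $A^2=Z\cdot Z+N$, where $N$ is the sum, over the crossings of a ray
$\R_+v$ with a ray $p_0+\R_+v'$, of $|\det(v,v')|$ times the total multiplicities of the two rays.
So $N\geq0$. If $v'$ is the direction of an end of $Z_i$ and $v$ that of an end not parallel to it,
take $p_0$ close to a positive multiple of $v-v'$. These two rays then cross, and $N\geq m_i$.
$\square$

\begin{lemma}
\label{nef}
If a limit at time $t$ contains no Maslov zero plane, then every $Z_i$ is embedded with
$n(Z_i)\geq0$, and all the ends of $Z$ are parallel. If $t$ is regular, $Z$ has no end.
\end{lemma}

{\bf Proof:}

Since $\ind(Z_i)\geq-1$, a component with $n(Z_i)<0$ is a closed sphere of index zero, and then
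$n(Z_i)=-1$. By (\ref{adj}), every component which is not an exceptional sphere has
$Z_i\cdot Z_i\geq0$. Write $Z=\sum m_iZ_i+\sum a_lE_l$, where the $E_l$ are the exceptional spheres
and the $Z_i$ now denote the other components. By (\ref{gen}), the $E_l$ contain none of the $k$
points. Since $Z\cdot E_l=A\cdot E_l\geq1$, we have $Z\cdot Z\geq\sum m_iZ_i\cdot Z_i+\sum a_l$. Put
$N=A^2-Z\cdot Z\geq 0$ and
$$I(Z_i)=Z_i\cdot Z_i+c(Z_i)\geq\ind(Z_i)+2\delta(Z_i)+\sum_{e\subset Z_i}(d_e-1).$$
Then
\begin{equation}
\label{count}
2k=A^2+c_1(A)\geq N+\sum m_iI(Z_i)+2\sum a_l .
\end{equation}
We have to show that all $\delta(Z_i)$ and $a_l$ vanish and that the ends are parallel.

Assume first that all $I(Z_i)$ are non-negative. Set $\rho=1$ if $Z$ has ends and $\rho=0$
otherwise. Lemma \ref{cap}, (\ref{gen}) and (\ref{count}) give
$$N+\rho+2\sum\delta(Z_i)+2\sum a_l\leq1,$$
with $0$ on the right if $t$ is regular. By part 4) of Lemma \ref{cap}, this proves the result.

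Assume now that some component $Y$, of multiplicity $m$, has $I(Y)<0$. Then $t$ is not regular,
$I(Y)=\ind(Y)=-1$, and $Y$ is embedded and has an end. By (\ref{gen}), $Y$ contains none of the
points, and the other $Z_i$ have non-negative indices. By part 2) of Lemma \ref{cap}, these indices
add up to at least $2k+1$. So (\ref{count}) gives $N<m$, and all the ends are parallel.

Let $\gamma$ be the geodesic of an end of $Y$. By (\ref{gen}), no other end of $Y$ lies over
$\gamma$. For $Z_i\neq Y$, let $s_i$ be the number of its ends over $\gamma$, let $b_i$ be the sum of
their multiplicities, and let $k_i$ be the number of points on $Z_i$. Applying (\ref{gen}) to $Y$
and $Z_i$ gives $\ind(Z_i)\geq2k_i+s_i$, hence
$$I(Z_i)\geq2k_i+b_i+2\delta(Z_i).$$
Parts 1) and 3) of Lemma \ref{cap} give $\sum m_ib_i\geq m$. So (\ref{count}) yields
$2k\geq 2k+2\sum\delta(Z_i)+2\sum a_l$, and we are done. $\square$

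\begin{lemma}
\label{wall}
If a limit contains a Maslov zero plane $\Delta$, then $\Delta$ is embedded and its end has
multiplicity one. The top level consists of one simple curve $Z'$ disjoint from $\Delta$ and of
$m\geq1$ copies of $\Delta$, without nodes. The inner pieces are $m$ annuli, each of which joins a
copy of $\Delta$ to an end of $Z'$.
\end{lemma}

{\bf Proof:}

Let $\tilde Z$ range over the non-constant components of the top level which do not cover $\Delta$.
Remove from $C_j$ the parts which converge to these components away from their punctures and nodes.
Each remaining component $Q$ has boundary circles coming from ends, and $\nu(Q)$ other ones coming
from nodes. Since $c(\Delta)=0$, additivity of the Euler characteristic gives
\begin{equation}
\label{euler}
2c_1(A)-\chi(C_j)=\sum_{\tilde Z}\ind(\tilde Z)+\sum_Q\big(\nu(Q)-\chi(Q)\big).
\end{equation}
The left side is $2k$, by adjunction. If $Q$ shrinks to a point, then $\nu(Q)-\chi(Q)>0$ by
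stability. Otherwise $Q$ contains an inner piece. The ends of the covers of $\Delta$ are positive
multiples of one class, so by Lemma \ref{cap} some boundary circle of $Q$ then comes from an end.

Call an end of $\tilde Z$, or of $Z_i\neq\Delta$, special if it lies over the geodesic of $\Delta$,
and let $s(\cdot)$ be the number of special ends. If $Q$ is a disc, the class of its boundary is a
multiple of that of the end of $\Delta$, so this boundary is special by part 3) of Lemma \ref{cap}.
Rewrite (\ref{euler}) as
$$2k=\sum_{\tilde Z}(\ind-s)(\tilde Z)+\sum_Q(\nu+s-\chi)(Q).$$
Each term of the second sum is non-negative. It vanishes only for a disc, or for an annulus with two
non-special ends. If $\tilde Z$ covers $Z_i$ with degree $d$, the Riemann--Hurwitz formula, applied
after filling in the special punctures, gives $(\ind-s)(\tilde Z)\geq d\,(\ind-s)(Z_i)$.

Now apply (\ref{gen}) to families which include $\Delta$. We get $(\ind-s)(Z_i)\geq0$ and
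$\sum_{Z_i\neq\Delta}(\ind-s)(Z_i)\geq2k$. The last inequality is strict if some end is not
ordinary. It is also strict if some end is not special, since the relation of Lemma \ref{cap} is
then independent of those satisfied by the special ends. Therefore all ends are special and
ordinary, and all the $Q$ are discs. As $C_j$ is connected, there is only one $\tilde Z$, and it is
a simple curve $Z'$ because $k>0$. An intersection point of $Z'$ and $\Delta$ would produce a double
point of $C_j$, so $Z'\cap\Delta=\emptyset$.

Let $Q$ be one of the discs, $d$ the multiplicity of the corresponding end of $Z'$, and $b$ the
total degree with which $Q$ covers $\Delta$. Then $d=b\,d_\Delta$, where $d_\Delta$ is the
multiplicity of the end of $\Delta$. Push $Q$ off itself by an isotopy which translates $\theta_2$
on $W$. An infinitesimal push gives the intersection number $c(Q)-\chi(Q)=-1$, since $Q$ is
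embedded. A small fixed push gives $b^2\Delta\cdot\Delta$, since $\theta_2$ is almost constant on
the inner pieces. These numbers differ by the writhe $d-1$ of the braid $\partial Q$. The sign is
opposite to the one in (\ref{adj}), because $Q$ and $Z'$ lie on opposite sides of this braid. Thus
$$b^2\,\Delta\cdot\Delta=-d .$$
By (\ref{adj}), $\Delta\cdot\Delta\geq-1+2\delta(\Delta)+d_\Delta-1$. So $\Delta\cdot\Delta=-1$,
$\delta(\Delta)=0$ and $d_\Delta=1$. Then $b^2=b$, hence $b=d=1$. $\square$ \\

We now construct the forms used for inflation. Given $\epsilon>0$ and a structure $J$ compatible
with $\omega_t$, call a two-form $\eta$ on $X$ $\epsilon$-positive for $J$ if
$\eta(u,Ju)\geq-\epsilon\,\omega_t(u,Ju)$ for all vectors $u$ on which $J$ is defined. If
$0\leq\kappa\epsilon<1$, then $(\omega_t+\kappa\eta)^2\geq(1-\kappa\epsilon)^2\omega_t^2$. When $J$
is defined only on $X\setminus L$, this inequality extends to $X$ by continuity. So
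$\omega_t+\kappa\eta$ is symplectic in both cases.

\begin{lemma}
\label{thom}
Let $\epsilon>0$.

1) Let $J$ be compatible with $\omega_t$ on $X$, and let $C$ be a closed connected embedded
$J$-holomorphic curve with $C\cdot C\geq0$. Then $C$ has Thom forms with arbitrarily thin support
which are $\epsilon$-positive for $J$.

2) If some limit at time $t$ contains no Maslov zero plane, there is a closed form of class $A$ on
$X$ which restricts to zero on $L$ and is $\epsilon$-positive for $J_t$.
\end{lemma}

{\bf Proof:}

1) Choose a tubular neighbourhood of $C$, with projection $\pi$, whose fibres are tangent to complex
lines along $C$. Choose a Euclidean metric on the normal bundle, and a metric connection whose Euler
form $F$ is non-negative. Let $\varrho$ be the radius and $\alpha$ the angular form, so that
$d\alpha=-\pi^*F$. Given $\varrho_0,\epsilon'>0$, there is a function $h$ on $[0,\varrho_0]$, equal
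to $0$ near $0$ and to $1$ near $\varrho_0$, with $0\leq\varrho h'\leq\epsilon'$. Set
$$\eta=d\big((h(\varrho)-1)\alpha\big)=\frac{h'(\varrho)}{\varrho}\,\Phi+(1-h(\varrho))\,\pi^*F,
\qquad \Phi=\varrho\,d\varrho\wedge\alpha .$$
The form $\Phi$ is a fibrewise area form composed with the vertical projection $\Pi$. Both $\Pi$ and
$d\pi$ are complex linear along $C$. Hence there are positive constants $M_i$, independent of small
$\varrho_0$ and $\epsilon'$, such that $\pi^*F(u,Ju)\geq-M_1\varrho|u|^2$ and
\begin{equation}
\label{Phi}
\Phi(u,Ju)\geq M_2|\Pi u|^2-M_3\varrho|\Pi u||u|\geq-M_4\varrho^2\omega_t(u,Ju).
\end{equation}
So $\eta$ is $\epsilon$-positive when $\varrho_0$ and $\epsilon'$ are small.

2) By Lemma \ref{nef}, we may apply this construction to each $Z_i$, with $F\geq0$ compactly
supported and with the same $h$ for all $i$. Over each end we take the fibre coordinates $U=p_2-P$,
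$V=\theta_2-\Theta$ and the trivial connection, so that $\Phi$ is a positive constant multiple of
$dU\wedge dV$. The tubular neighbourhood is now only immersed, with a bounded number of sheets. We
push $\eta$ forward by summing over the sheets.

Let us check that the lower bound (\ref{Phi}) is uniform on an end. The $(0,1)$-part of
$\xi=f\,dU+\ii\,dV$ is $-\beta\bar\zeta_1$, where
$$2\beta=P_{p_1}-\Theta_{\theta_1}+\ii\big(fP_{\theta_1}+\Theta_{p_1}/f\big).$$
We have $f\,dU\wedge dV(u,J_tu)=|\xi^{1,0}(u)|^2-|\xi^{0,1}(u)|^2$ and
$|\zeta_1(u)|^2\leq f\omega_t(u,J_tu)$, so that
$$dU\wedge dV(u,J_tu)\geq-|\beta|^2\omega_t(u,J_tu).$$
By (\ref{CR}), $\beta$ vanishes for $U=0$, and it depends on $(U,V)$ only through $f$. Since
$|\partial_Uf|\leq K/p_1^2$ and $|\partial_U(1/f)|\leq1/K$, the estimate (\ref{decay}) gives
$\beta=O(|U|)$, as required.

Now fix $h$. Multiply $P$ and $\Theta$ by a cut-off function of $p_1/\tau$, equal to $0$ for
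$p_1\leq\tau$ and to $1$ for $p_1\geq2\tau$. By (\ref{decay}), the new $\beta$ is $O(\tau)$ where
$p_1\leq2\tau$. As $h'/\varrho$ is bounded, the loss of positivity tends to zero with $\tau$.

For $0<p_1<\tau$, the end $e$ now contributes $d_e\,\psi(p_2^2+\theta_2^2)\,dp_2\wedge d\theta_2$,
where $\psi$ depends only on $h$. All ends are parallel. By Lemma \ref{cap}, the two orientations of
any geodesic carry the same total multiplicity of ends. Hence the sum of our forms, with weights
$m_i$, extends to a smooth closed form across $\{p_1=0\}$. Near $L$ it is proportional to
$dp_2\wedge d\theta_2$, so it restricts to zero on $L$. It is dual to the closure of $Z$, whose
class is $A$ modulo the rationally trivial class $[L]$. $\square$ \\

Fix a smooth function $\kappa:[0,1]\to\R_+$ and $\epsilon>0$ with $\epsilon\max\kappa<1$. Let
$\mathcal P$ be the space of triples $(t,\Omega,L')$, where $\Omega$ is a symplectic form of class
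$[\omega_t]+\kappa(t)A$ and $L'$ is an $\Omega$-Lagrangian torus.

Let $C$ be a connected embedded $\omega_t$-symplectic surface of class $A$, disjoint from an
$\omega_t$-Lagrangian torus $L'$. Choose a compatible $J$ which makes $C$ holomorphic, and a closed
form $\eta$ of class $A$, supported away from $L'$, which is $\epsilon'$-positive for some
$\epsilon'<\epsilon$. Denote by $[t,L',C]$ the path component of $(t,\omega_t+\kappa(t)\eta,L')$ in
$\mathcal P$. For given $J$, the possible forms $\eta$ make up a non-empty convex set, and each of
them remains possible for nearby $(t,L',J)$. The space of choices of $J$ is connected. So $[t,L',C]$
does not depend on the choices and is constant along paths of such triples $(t,L',C)$.

The next lemma lets the torus pass through $C$. Take coordinates along a primitive vector, and set
$L^c=\{p_1=0,\,p_2=c\}$. Let $D$ be an embedded $\omega_t$-symplectic disc which coincides near $L$
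with the flat cylinder $\{p_2=\theta_2=0\}$. Assume that the subdisc bounded by $D\cap L$ lies on
the side $p_1<0$, and that its normal bundle has degree $-1$ relative to
$(\partial_{p_2},\partial_{\theta_2})$.

\begin{lemma}
\label{cross}
There is an arbitrarily thin symplectically embedded product of round discs $B=B_x\times B_y$, with
$D=\{y=0\}$, such that the following holds for all small $c>0$. Let $C$ be a connected embedded
symplectic surface of class $A$. Assume that $C\cap B$ consists of $m$ graphs of functions $y(x)$
which are $C^1$-small enough, depending on $c$, and that $C\setminus B$ misses $L^{c'}$ for all
$|c'|\leq c$. Then $[t,L^{-c},C]=[t,L^c,C]$.
\end{lemma}

{\bf Proof:}

Rescale $p_1$ and $\theta_1$ by inverse factors, so that $\theta_1$ has period one near $D\cap L$.
Let $a$ be the area of the subdisc. The formulas
$$p_1=\pi|x|^2-\pi|y|^2-a,\qquad 2\pi\theta_1=\arg x,\qquad p_2+\ii\theta_2=xy/|x|$$
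define symplectic coordinates $(x,y)\in\C^2$ near $D\cap L$. In these coordinates, $\partial_{p_2}$
has winding number $-1$ along this circle. By the assumption on the normal degree and the symplectic
neighbourhood theorem, they extend to a product $B$ around $D$. Fix a concentric disc $B_x'$ in the
interior of $B_x$, of area $a'>a$, and take $B_y$ of area less than $a'-a$. For thin $B$ and small
$c'$, the torus $L^{c'}$ meets $B$ only in the annulus given by the above formulas.

Precompose all the functions $y(x)$ with a homotopy of $B_x$, fixed near the boundary, from the
identity to a map which collapses $B'_x$ to the origin. The graphs stay disjoint, symplectic and
inside $\{|y|<c/4\}$. So we may assume that they are constant over $B_x'$. In Lemma \ref{thom}, we
may then choose $J$, the tubular neighbourhood and the connection to be products over $B'_x$. The
support of $\eta$ meets the tori $L^{c'}$, $|c'|\leq c$, only in $B'_x\times\{|y|<c/2\}$.

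On $B'_x\times B_y$, the form $\Omega=\omega_t+\kappa(t)\eta$ is the sum of the standard form in $x$
and of an area form in $y$, which is standard for $|y|\geq c/2$. After changing the coordinate $y$
inside $\{|y|<c/2\}$, this area form is invariant under rotations. Let $G(s)$ be the area it gives
to $\{|y|\leq s\}$, so that $G(s)=\pi s^2+m\kappa(t)$ for $s\geq c/2$. The circle action of weights
$(1,-1)$ preserves $\Omega$, with moment map $H=\pi|x|^2-G(|y|)$. The annuli $L^{\pm c}\cap B$ are
invariant and lie in the level
$$\Sigma=\{H=a-m\kappa(t)\}\subset B_x'\times B_y .$$
We may assume that $a\neq m\kappa(t)$, after translating all the tori slightly in the direction
$p_1$. Then $\Sigma$ is a solid torus with a free action. Its core lies in $\{y=0\}$ if
$a>m\kappa(t)$, and in $\{x=0\}$ otherwise.

The quotient of $\Sigma$ is a disc. The function $z=xy/|x|$ identifies the collar $\{|y|\geq c/2\}$
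of this disc with the corresponding collar of $B_y$. Extend $z$ to a diffeomorphism from the
quotient onto $B_y$. The preimage in $\Sigma$ of the arc $\{\operatorname{Re}z=c'\}$ is an embedded
$\Omega$-Lagrangian annulus, which coincides with $L^{c'}$ where $|y|\geq c/2$. Replacing
$L^{c'}\cap B$ by this annulus, for $|c'|\leq c$, gives an $\Omega$-Lagrangian isotopy from $L^{-c}$
to $L^c$. $\square$

\begin{proposition}
\label{inflate}
For every deformation $(\omega_t,L_t)$, admissible class $A$ and smooth function $\kappa\geq0$, the
space $\mathcal P$ contains a path from $t=0$ to $t=1$. It can be chosen to start at
$(0,\omega_0,L_0)$ if $\kappa(0)=0$, and to end at $(1,\omega_1,L_1)$ if $\kappa(1)=0$.
\end{proposition}

{\bf Proof:}

Call $t$ good if there is a closed form $\eta$ of class $A$ which restricts to zero on $L$ and is
$\epsilon'$-positive for $J_t$, with $\epsilon'<\epsilon$. By convexity, the component $\Gamma(t)$
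of $(t,\omega_t+\kappa(t)\eta,L)$ in $\mathcal P$ does not depend on $\eta$. Since $\omega_t$ and
$J_t$ are independent of $t$ on $W$, good times form an open set, on which $\Gamma$ is locally
constant. Regular times are dense, and they are good by Lemma \ref{thom}. We must prove that
$\Gamma(0)=\Gamma(1)$. For this, it suffices to show that $\Gamma(t_-)=\Gamma(t_+)$ for all regular
times $t_-<t_+$ close enough to a time $t_0$ which is not good.

By Lemma \ref{thom}, every limit at time $t_0$ contains the Maslov zero plane $\Delta$ and is
described by Lemma \ref{wall}. Take coordinates in which the end of $\Delta$ lies on the side
$p_1<0$, and set $V_s=\{|q_1|\leq s,\ |q_2|\leq s\}$. We measure distances with the metric
$f^2|dp|^2+|d\theta|^2$ on $W$, extended to $X$ in the conformal class of
$\omega_t(\cdot,J_t^R\cdot)$. These metrics have uniformly bounded geometry, and a plane which is
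close enough to a complex line is symplectic.

We claim that for $t$ close to $t_0$ and $R$ large, every $(t,C)\in\mathcal M_R$ such that $C$ meets
$V_2$ has the following shape, with any prescribed precision.

\begin{itemize}
\item $C\cap V_5$ consists of $m$ annuli, which are $C^1$-close to one flat cylinder.
\item Their boundary circles in $\{q_1=5\}$ bound disjoint discs $D_1,\dots,D_m\subset C$ which
contain them. These discs have normal degree $-1$, and are $C^1$-small normal graphs over $D_1$.
\item The rest of $C$ stays at a definite distance from the subdisc of $D_1$ bounded by its circle
in $V_5\cap\{q_1=4\}$.
\end{itemize}

It is enough to check this along a sequence which converges to a limit. By Lemma \ref{cap},
$\theta_2$ is constant on the components of the lower levels, and hence so is $p_2$. The ends have
multiplicity one, so these components are flat cylinders or half-cylinders, covered once. Thus the
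$m$ inner annuli are graphs over $(p_1,\theta_1)$, whose tangent planes converge uniformly to the
flat direction. Outside the neck, the discs converge smoothly to $\Delta$, and the rest of the curve
converges to $Z'$, which misses $\Delta$. It remains to see that the annuli stay close to each
other. Two of the discs give disjoint sections of the normal bundle of $\Delta$, whose relative
degree is $-1$. So the difference of the two graphs has non-zero winding number on every circle
$\{p_1=\mathrm{const}\}$, and their coordinates $p_2$ agree somewhere on this circle. As both graphs
are almost flat and have almost the same coordinate $\theta_2$, their distance tends uniformly to
zero. This proves the claim.

Fix $t_\pm$, then a large $R$, and then an arc $(t(\tau),C_\tau)$ of $\mathcal M_R$ which goes from
$t_-$ to $t_+$ within $[t_-,t_+]$. By Lemma \ref{nef}, the curves at its endpoints avoid the region
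where $J_t^R\neq J_t$. So $[t(\tau),L,C_\tau]$ equals $\Gamma(t_-)$ at one endpoint and
$\Gamma(t_+)$ at the other. The parameters for which $C_\tau$ meets $L$ are covered by finitely many
disjoint intervals, along which $C_\tau$ meets $V_2$ and at whose endpoints it misses $V_1$. We show
that $[t(\tau),L,C_\tau]$ is the same at both endpoints of such an interval.

First apply to $C_\tau$ a family of $C^1$-small diffeomorphisms supported in $V_4$, so that
$D_1\cap V_3$ becomes a flat cylinder. We may arrange that its coordinate $p_2=s(\tau)$ vanishes
transversally. Next, multiply the normal sections defining $D_2,\dots,D_m$ by a positive cut-off
function. We take it equal to a small constant $\sigma$ on the subdisc bounded by $\{q_1=3\}$, and
to $1$ beyond the circle $\{q_1=4\}$. By the claim, both changes are isotopies of embedded
symplectic surfaces. At the endpoints of the interval, they take place away from $L$.

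At each of the finitely many zeros of $s$, apply Lemma \ref{cross} to the subdisc of $D_1$ bounded
by $\{q_1=2\}$. Choose the products $B$ thin enough to miss $C_\tau\setminus\bigcup D_i$, then a
common small $c$, and finally $\sigma$ small enough for the hypotheses of the lemma to hold. For
small $\sigma$, the surface $C_\tau$ misses $L^{-c}$ whenever $s(\tau)\geq0$, and misses $L^c$
whenever $s(\tau)\leq0$. Follow the interval using the first torus in the first case and the second
torus in the second. The resulting component of $\mathcal P$ is constant between the zeros of $s$,
and does not change at these zeros by Lemma \ref{cross}. At the endpoints, $L^{\pm c}$ is joined to
$L$ by translation in the complement of $C_\tau$. Hence $\Gamma(t_-)=\Gamma(t_+)$. $\square$ \\

{\bf Proof of Theorem \ref{defo}:}

Using rational symplectic forms close to $\omega_0$, choose a basis $A_1,\dots,A_b$ of $H^2(X;\R)$
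made of admissible classes, in which $[\omega_0]$ has positive coordinates. Write
$[\omega_t]=\sum\alpha_i(t)A_i$. Since $\alpha_i(0)=\alpha_i(1)>0$, the functions
$$\kappa_i(t)=\big(1+Mt(1-t)\big)\alpha_i(0)-\alpha_i(t)$$
are non-negative for $M$ large. They vanish at $0$ and $1$. Apply Proposition \ref{inflate}
successively to $(A_1,\kappa_1),\dots,(A_b,\kappa_b)$. At each step, $t$ is a function on the new
parameter interval, and we compose the next $\kappa_i$ with it. We obtain a deformation from
$(\omega_0,L_0)$ to $(\omega_1,L_1)$ along which the class of the form is a positive multiple of
$[\omega_0]$. After rescaling, this is a deformation $(\Omega_\tau,L'_\tau)$ with constant class.
Moser's theorem gives an isotopy $\phi_\tau$ with $\phi_\tau^*\Omega_\tau=\omega_0$. Then
$\phi_\tau^{-1}(L'_\tau)$ is the required Lagrangian isotopy, with $\phi=\phi_1$. $\square$

\begin{lemma}
\label{exc}
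In a closed symplectic four-manifold, a Lagrangian torus $L$ can be disjoined by a Hamiltonian
isotopy from any finite union of disjoint exceptional spheres.
\end{lemma}

{\bf Proof:}

Choose a generic structure $J$ on $X\setminus L$ as above. All $J$-curves have non-negative index,
by the Riemann--Hurwitz formula in the case of multiple covers. By \cite{McD1} and positivity of
intersections, the given spheres are isotopic, through disjoint embedded symplectic spheres, to
$J^R$-holomorphic ones. Such an isotopy extends to a Hamiltonian isotopy. So it suffices to show
that a limit of these spheres, as $R\to\infty$, has no end.

Write (\ref{euler}) for such a limit, with $\tilde Z$ ranging over all the non-constant components
of the top level. The left side is zero. Inner pieces have at least two ends, so no term on the
right is negative. Hence there is no node, and every $\tilde Z$ has index zero and thus an even
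number of ends. The components $\tilde Z$ and the inner pieces are then the vertices of a finite
tree with no vertex of valence one. This tree is a point. $\square$ \\

{\bf Proof of Theorem \ref{main}:}

Call a Lagrangian torus local if it lies in a symplectically embedded round ball. By homotheties and
Theorem A of \cite{DGI} for $\R^4$, a local torus is Lagrangian isotopic to a tiny Clifford torus
centred in this ball. Any two embeddings of balls become isotopic once restricted to a small enough
ball. So all local tori are Lagrangian isotopic. Symplectomorphisms preserve local tori. By Theorem
\ref{defo}, it therefore suffices to find a deformation from $(\omega,L)$ to $(\omega,L')$ with $L'$
local.

We use the classification of symplectic forms on rational manifolds \cite{McD1,LM,LL}. Up to
diffeomorphism and scaling, $\omega$ is either a split form on $S^2\times S^2$, or the blow-up of
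the Fubini--Study form of $\C P^2$ along disjoint closed balls $B_1,\dots,B_N$.

In the second case, Lemma \ref{exc} lets us assume that $L$ misses the exceptional spheres, so that
it lies in $\C P^2\setminus\bigcup B_i$. By \cite{DGI}, there is a Lagrangian isotopy in $\C P^2$
from $L$ to a torus $L'$ contained in a Darboux ball disjoint from the $B_i$. The trace of this
isotopy is compact and has measure zero. Shrink and translate each $B_i$ within itself until it
misses this trace. Blowing up gives a path of symplectic forms on $X$, for which $L$ and $L'$ stay
Lagrangian. We follow this path with $L$, perform the isotopy from $L$ to $L'$, and follow the path
backwards with $L'$. This is the required deformation.

In the first case, choose an admissible class $A$ and $\kappa\geq0$ such that $[\omega]+\kappa A$
gives the same area to both factors. Proposition \ref{inflate}, applied to the constant deformation,
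joins $(\omega,L)$ to a pair whose form has this class. By the classification, this form is
diffeomorphic to a monotone split form. So by \cite{DGI}, the torus is Lagrangian isotopic to an
arbitrarily small Clifford torus in any given Darboux ball. We now return to $\omega$ along the same
path of forms, carrying this small torus in a family of Darboux balls. $\square$

\subsection{Remarks}

\begin{enumerate}
\item Theorem \ref{main} solves the Lagrangian knot problem of \cite{EP}, up to Lagrangian isotopy,
for tori in rational four-manifolds. The study of this problem by neck stretching goes back to Hofer
and Luttinger and to Ivrii's thesis, see the account in \cite{DGI}. To our knowledge, $\C P^2$ and
the monotone $S^2\times S^2$ were the only closed cases known. These two cases are used in our proof
and are not reproved.

\item Inflation is due to Lalonde and McDuff, and the deduction of Theorem \ref{defo} from
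Proposition \ref{inflate} follows \cite{McD2}. Inflation along spheres in the presence of a
Lagrangian torus appears in \cite{DGI,CS}. Part 1) of Lemma \ref{thom} is a form of the tame
inflation lemma, for which see \cite{McD3,CPP}.

\item Part 4) of Lemma \ref{cap} is a quadratic version of the capping argument of \cite{Wel}, and
part 2) is an analogue of the Menelaus relation for curves in $(\C^*)^2$, compare \cite{Mik}. The
inequality (\ref{count}) is modelled on the index inequalities of Taubes \cite{T} and Hutchings
\cite{Hut}.

\item Lemma \ref{exc} is proved by the index argument used for Theorem C of \cite{DGI}. It shows
that a Lagrangian torus and an exceptional sphere never have to intersect, a question raised in
\cite{Wel}.

\item Our isotopies come with no control on their flux, and we do not treat irrational ruled
surfaces. Is a Lagrangian torus in such a surface determined, up to Lagrangian isotopy, by the
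conjugacy class of the image of its fundamental group?
\end{enumerate}

\subsection{Examples}

\begin{enumerate}
\item Theorem \ref{main} applies to $S^2\times S^2$ with factors of different areas, and to blow-ups
of any number of balls of any sizes. In particular, it applies when $c_1\cdot[\omega]\leq0$. The
class $[\omega]$ is then not a positive combination of classes of symplectic spheres of non-negative
square, which is why we use curves of arbitrary genus.

\item Vianna \cite{Via} constructed infinitely many monotone tori in del Pezzo surfaces which are
pairwise not Hamiltonian isotopic. So Lagrangian isotopy cannot be replaced by Hamiltonian isotopy
in Theorem \ref{main}, even for monotone tori.

\item In $\C^2$, consider the tori $\{|x|^2-|y|^2=h,\ xy\in\gamma\}$, where $\gamma$ is a simple
closed curve, see \cite{EP,Aur}. When $\gamma$ passes through the origin, such a torus bounds a disc
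of Maslov index zero, which lies in $\{y=0\}$ if $h>0$ and in $\{x=0\}$ if $h<0$. This is the local
model of Lemma \ref{cross}, where the inflation may change the sign of $h$.

\item Some hypothesis on $X$ is needed in Theorem \ref{main}. In $S^2\times T^2$, the product of a
circle with an essential circle is not homotopic to a local torus. Vidussi \cite{Vid} found a simply
connected symplectic four-manifold with infinitely many homologous Lagrangian tori which are
pairwise not smoothly isotopic.
\end{enumerate}

\end{document}
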